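\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[text={6.5in,8.5in},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Uniformly convex metric spaces\\ are not coarsely universal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Eskenazis, Mendel and Naor proved that some metric space embeds coarsely into no CAT(0) space. Their theorem, like the metric theory of cotype and of Markov cotype on which it rests, needs a convexity inequality of power type. For Banach spaces this assumption is removed by Pisier's renorming theorem. We remove it for metric spaces. Every uniformly convex geodesic space with convex distance functions, whatever its modulus, has sharp metric cotype $q$ and metric Markov cotype $q$, both with exponent $2$, for a finite $q$ of optimal order. Without any convexity of the distance functions, H\"older mappings of small exponent into a complete uniformly convex space always extend, and one locally finite metric space embeds coarsely into no uniformly convex space, even if the modulus depends on the scale.\\[0.1cm]

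\noindent{\em MSC:} Primary: 46B85, 51F30, 53C23; Secondary: 46B20, 54C20, 60J10.\\

\noindent{\em Keywords:} uniform convexity, geodesic spaces, coarse embeddings, metric cotype, Markov cotype, H\"older extension, effective bounds.
\end{abstract}

\section{Introduction}

A Banach space is {\em uniformly convex}, in the sense of Clarkson \cite{Cla}, if for every $\eps\in(0,2]$ there is $\delta(\eps)>0$ such that
\begin{equation}\label{clarkson}
\|x\|\le1,\quad\|y\|\le1,\quad\|x-y\|\ge\eps\quad\Longrightarrow\quad
\Big\|\frac{x+y}2\Big\|\le1-\delta(\eps).
\end{equation}
The modulus $\delta$ may tend to $0$ faster than every power of $\eps$. Nevertheless, Pisier \cite{Pis} proved that there is an equivalent norm whose modulus is at least $c\eps^q$ for some $q<\infty$. Most quantitative results on uniformly convex spaces begin with this theorem.

Condition \eqref{clarkson} involves only distances and midpoints, so it makes sense in a geodesic space. In this form it is used in metric fixed point theory \cite{GR,KL,Leu}, in the multiplicative ergodic theorem of Karlsson and Margulis \cite{KM}, and in the superrigidity theorem of Gelander, Karlsson and Margulis \cite{GKM}. See also \cite{Foe,Kel}. None of these works assumes a modulus of power type.

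The situation is different in the theory of metric embeddings. Gromov \cite[p.~218]{Gro} asked for obstructions to coarse embeddings into infinite-dimensional spaces of nonpositive curvature. Eskenazis, Mendel and Naor \cite{EMN} found one for all CAT(0) spaces and, more generally, for {\em $q$-barycentric} spaces. In such a space there is a constant $\beta$, and every finitely supported probability measure $\mu$ has a point $\mathfrak B(\mu)$, such that
\begin{equation}\label{bary}
d(\mathfrak B(\mu),z)^q+\beta^{-q}\int d(\mathfrak B(\mu),y)^q\,d\mu(y)\le\int d(y,z)^q\,d\mu(y)
\quad\text{for all }z.
\end{equation}
They deduced from \eqref{bary} a sharp form of the metric cotype inequality of \cite{MN08}, which excludes coarse copies of $\ell_r$ for $r>q$. Hypotheses of power type also underlie the nonlinear versions, due to Mendel and Naor \cite{MN13} and Ohta \cite{Oht}, of Ball's Markov cotype and extension theorem \cite{Bal}, as well as the fixed point theorem of Naor and Silberman \cite{NS}.

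This leaves the following problem. {\em Can a uniformly convex geodesic space contain every separable metric space coarsely? If not, does it satisfy estimates of power type?} To our knowledge both questions were open, even for the Busemann spaces considered in \cite{GKM,KM}. Pisier's proof is not available here. It renorms the space by means of martingales, and it relies on linearity and on the tower property of conditional expectations, which fails for nonlinear barycenters.

\medskip
{\em We answer the first question negatively for all uniformly convex metric spaces, and the second affirmatively for those with convex distance functions. The exponents are explicit and depend on a single value of the modulus.}

\medskip
Section \ref{s:def} describes the classes of spaces and proves a three-point inequality. In Section \ref{s:pred} we apply it to best predictors along a Markov chain. The result is a smoothing operation that decreases energy by a fixed factor and moves a mapping by an amount proportional to that energy. It can therefore be iterated, at a total cost bounded by a geometric series. Obtaining a power law by iterating a fixed gain is a classical idea in the theory of superreflexive spaces \cite{Jam,Pis}. The point here is to iterate on mappings, so that no barycenters need to be composed.

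Sharp metric cotype is proved in Section \ref{s:cot}. Metric Markov cotype is proved in Section \ref{s:mar}, with applications to nonlinear spectral gaps and to group actions.

The next two sections do not assume that distance functions are convex. Section \ref{s:hol} contains an extension theorem for H\"older mappings defined on subsets of arbitrary metric spaces. Section \ref{s:scale} answers the first question in full generality. Its proof is a metric version of Kalton's argument for reflexive Banach spaces \cite{Kal}, which is listed in \cite{EMN} among the methods that had not yielded a result for CAT(0) spaces. In Section \ref{s:eff} we compute the cotype exponent and show that its order is optimal.

Two limitations should be kept in mind. We do not construct an equivalent metric satisfying \eqref{bary}, and in our inequalities the moment exponent $s$ is in general smaller than $q$, whereas \eqref{bary} gives $s=q$. Also, the space in Section \ref{s:scale} does not have bounded geometry, so the question in \cite{EMN} about such spaces is not answered here.

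\section{Classes of uniformly convex spaces: definitions and properties}\label{s:def}

A {\em center map} on a metric space $(X,d)$ is a mapping $(x,y)\mapsto x\star y$ from $X\times X$ to $X$ such that
\begin{equation}\label{ball}
d(z,x\star y)\le\max\{d(z,x),d(z,y)\}\qquad\text{for all }x,y,z\in X.
\end{equation}
No continuity is required. The main example is the midpoint map of a geodesic space with convex balls. From now on $X$ carries a center map. Its {\em modulus of convexity} is
\[
\delta(\eps)=\inf\Big\{1-\frac{d(z,x\star y)}r\ \Big|\ r>0,\ d(z,x)\le r,\ d(z,y)\le r,\ d(x,y)\ge\eps r\Big\},
\]
with $\inf\emptyset=1$. We say that $X$ is
\begin{enumerate}
\item {\em uniformly convex} if $\delta(\eps)>0$ for all $\eps\in(0,2]$;
\item {\em uniformly convex on bounded sets} if for all $r,\eps>0$ there is $\theta(r,\eps)>0$ such that
\[
d(z,x\star y)\le\max\{d(z,x),d(z,y)\}-\theta(r,\eps)
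\]
whenever $d(z,x),d(z,y)\le r$ and $d(x,y)\ge\eps$;
\item {\em $p$-convex}, where $1\le p<\infty$, if for all $x,y,z\in X$,
\[
d(z,x\star y)^p\le\tfrac12d(z,x)^p+\tfrac12d(z,y)^p.
\]
\end{enumerate}

A geodesic space with convex distance functions, in particular a Busemann space, is $1$-convex. Thus the uniformly convex Busemann spaces of \cite{GKM,KM} satisfy (1) and (3). A $q$-barycentric space is uniformly convex and $q$-convex: apply \eqref{bary} to the uniform measure on $\{x,y\}$.

In the $UCW$-hyperbolic spaces of \cite{KL,Leu} the modulus depends on the scale. One has $d(z,x\star y)\le(1-\eta(r,\eps))r$ whenever $d(z,x),d(z,y)\le r$ and $d(x,y)\ge\eps r$, where $\eta>0$ is nonincreasing in $r$. Every such space satisfies (2). Indeed, in (2) we may assume $\eps\le2r$, and the maximum lies in $[\eps/2,r]$, so $\theta(r,\eps)=\frac\eps2\eta(r,\eps/r)$ works. In the same way, (1) implies (2).

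\subsection{A three-point inequality}

\begin{lemma}\label{three}
Let $X$ be $p$-convex, let $\delta(\eps)>0$ for some $\eps\in(0,1)$, and let $s>p$. There are $a\in(0,1)$ and $K\ge1$, depending only on $p,s,\eps,\delta(\eps)$, such that for all $x,y,z\in X$,
\begin{equation}\label{3pt}
d(x,y)^s\le a^sM+K\big(M-d(z,x\star y)^s\big),
\qquad M:=\frac{d(z,x)^s+d(z,y)^s}2.
\end{equation}
\end{lemma}

\begin{proof}
Write $\delta=\delta(\eps)$, fix $a\in(\eps,1)$ and put $\tau=\max\{\eps/a,1-\delta/2\}<1$. Define
\begin{equation}\label{kappa}
\kappa_1=1-\Big(\frac{1-\delta}\tau\Big)^s,\qquad
\kappa_2=1-\max_{0\le t\le\tau}\frac{((1+t^p)/2)^{s/p}}{(1+t^s)/2}.
\end{equation}
Both numbers are positive, the second by strict convexity of $t\mapsto t^{s/p}$. Choose $0<\kappa\le\min\{\kappa_1,\kappa_2\}$ and put $K=2^s/\kappa$.

By $p$-convexity, $d(z,x\star y)^s\le M$. Let $u$ and $v$ be the larger and the smaller of $d(z,x)$ and $d(z,y)$. We may assume $u>0$. There are three cases.
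\begin{enumerate}
\item If $v\ge\tau u$ and $d(x,y)<\eps u$, then $M\ge(\tau u)^s$, so $d(x,y)^s\le a^sM$.
\item If $v\ge\tau u$ and $d(x,y)\ge\eps u$, then $d(z,x\star y)^s\le(1-\delta)^su^s\le(1-\kappa_1)M$.
\item If $v<\tau u$, then $p$-convexity gives $d(z,x\star y)^s\le(1-\kappa_2)M$.
\end{enumerate}
In the last two cases, $d(x,y)^s\le(u+v)^s\le2^sM\le K(M-d(z,x\star y)^s)$.
\end{proof}

{\bf Convention:} In Sections \ref{s:pred}--\ref{s:mar}, the space $X$ and the numbers $s,a,K$ are as in Lemma \ref{three}. We fix an even integer $k=2h\ge4$ and numbers $b,q$ with
\begin{equation}\label{param}
a^s+\frac Kk\le b^s<1,\qquad b=k^{-1/q}.
\end{equation}
Since $K\ge1$, we have $s\le q<\infty$. We write $\|U\|_s=(\E|U|^s)^{1/s}$. The letter $C$ denotes constants depending only on these parameters.

\subsection{Coarse and uniform embeddings}

For a mapping $\varphi$ from a metric space $(Y,\varrho)$ to $X$, put
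\[
\omega_\varphi(t)=\inf_{\varrho(u,v)\ge t}d(\varphi(u),\varphi(v)),\qquad
\Omega_\varphi(t)=\sup_{\varrho(u,v)\le t}d(\varphi(u),\varphi(v)).
\]
It is a {\em coarse embedding} if $\Omega_\varphi$ is finite and $\omega_\varphi(t)\to\infty$ as $t\to\infty$. It is a {\em uniform embedding} if $\omega_\varphi(t)>0$ for $t>0$ and $\Omega_\varphi(t)\to0$ as $t\to0$.

Uniqueness of geodesics does not restrict such embeddings. The norm $\|x\|_\infty+(\sum_n2^{-n}x_n^2)^{1/2}$ on $\ell_\infty$ is strictly convex and equivalent to the usual one. It therefore defines a Busemann space containing a bi-Lipschitz copy of every separable metric space.

\section{Best predictors along a Markov chain}\label{s:pred}

Let $Z_0,\dots,Z_k$ be a Markov chain with finitely many states, not necessarily homogeneous in time. For $1\le l\le k$, let $Z_l'$ be a second successor of $Z_{l-1}$. This means that, given $Z_0,\dots,Z_{l-1}$, the variables $Z_l$ and $Z_l'$ are independent and have the same law. All mappings in this section go from the state space to $X$.

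\begin{proposition}\label{key}
Suppose that $\inf_g\|d(f(Z_0),g(Z_k))\|_s<R$. Then there are mappings $g_1,\dots,g_k$ such that
\begin{align}
\|d(f(Z_0),g_l(Z_l))\|_s&<R\qquad(1\le l\le k),\label{key1}\\
\frac1k\sum_{l=1}^k\E\,d(g_l(Z_l),g_l(Z_l'))^s&<(bR)^s.\label{key2}
\end{align}
\end{proposition}

\begin{proof}
Put
\[
\rho_l=\inf_g\E\,d(f(Z_0),g(Z_l))^s
=\E\Big[\inf_{x\in X}\E\big(d(f(Z_0),x)^s\mid Z_l\big)\Big].
\]
Given $Z_{l-1}$, the pair $(Z_l,Z_l')$ is independent of $Z_0$. Conditioning on $(Z_{l-1},Z_l,Z_l')$ therefore shows that
\begin{equation}\label{markov}
\E\,d(f(Z_0),W)^s\ge\rho_{l-1}
\end{equation}
for every $X$-valued function $W$ of $(Z_l,Z_l')$. In particular, $0=\rho_0\le\rho_1\le\dots\le\rho_k<R^s$.

For $\sigma>0$, choose $g_l$ with $\E\,d(f(Z_0),g_l(Z_l))^s\le\rho_l+\sigma$. Apply \eqref{3pt} to $z=f(Z_0)$, $x=g_l(Z_l)$ and $y=g_l(Z_l')$. We have $\E M\le\rho_l+\sigma$, and $\E\,d(z,x\star y)^s\ge\rho_{l-1}$ by \eqref{markov}. Hence
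\[
\E\,d(g_l(Z_l),g_l(Z_l'))^s\le a^s\rho_l+K(\rho_l-\rho_{l-1})+(a^s+K)\sigma.
\]
The middle terms telescope, so the average over $l$ is at most $b^s\rho_k+(a^s+K)\sigma$. Both conclusions follow when $\sigma$ is small enough.
\end{proof}

\section{A metric cotype theorem}\label{s:cot}

In this section $x$ is uniform in $\Z_{2m}^n$, the vector $\eps$ is uniform in $\{-1,1\}^n$ and independent of $x$, and $e_1,\dots,e_n$ is the standard basis.

\begin{theorem}\label{cotype}
For every $n\ge1$, every even $m\ge2$ and every $f:\Z_{2m}^n\to X$,
\begin{equation}\label{cot}
\Big(\frac1n\sum_{i=1}^n\E\,d(f(x+me_i),f(x))^s\Big)^{1/s}
\le\Big(\frac4{1-b}+\frac{2m}{b\,n^{1/q}}\Big)\|d(f(x+\eps),f(x))\|_s.
\end{equation}
\end{theorem}

Let $m$ be the least even integer with $m\ge n^{1/q}$, so that $m\le3n^{1/q}$. Then \eqref{cot} gives
\[
\sum_{i=1}^n\E\,d(f(x+me_i),f(x))^s\le C\,m^sn^{1-s/q}\,\E\,d(f(x+\eps),f(x))^s.
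\]
This is metric cotype $q$ with exponent $s$ in the sense of \cite{MN08}, written with the sign vectors used in \cite{EMN}. The scaling parameter $m$ has the sharp order $n^{1/q}$. The following consequence is obtained as in those papers.

\begin{corollary}\label{lr}
If $q<r<\infty$, then $\ell_r$ admits neither a coarse nor a uniform embedding into $X$.
\end{corollary}

\begin{proof}
The real and complex spaces $\ell_r$ are isomorphic over the reals, so we may use complex scalars. Given $\varphi:\ell_r\to X$ and $\lambda>0$, take $m$ as above and
\[
f(x)=\varphi\big(\lambda e^{\pi\mathrm ix_1/m},\dots,\lambda e^{\pi\mathrm ix_n/m},0,\dots\big).
\]
Then \eqref{cot} yields $\omega_\varphi(2\lambda)\le C\,\Omega_\varphi(\pi\lambda n^{1/r-1/q})$. Let $n\to\infty$. The choice $\lambda=n^{1/q-1/r}$ excludes coarse embeddings, and $\lambda=1$ excludes uniform ones.
\end{proof}

\subsection{Proof of Theorem \ref{cotype}}

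For $S\subseteq\{1,\dots,n\}$, let $\eps_S$ agree with $\eps$ on $S$ and vanish elsewhere. Let $\eps'$ be a copy of $\eps$ independent of $(x,\eps)$, and put
\[
D_S(f)=\|d(f(x+\eps_S),f(x+\eps_S'))\|_s,\qquad
\Lambda_i(f)=\|d(f(x+me_i),f(x))\|_s.
\]

\begin{lemma}\label{blocks}
Let $c_0=m$ and $c_j=2+bc_{j-1}$. If $|S|=k^j$, then for every $f$,
\[
\Big(\frac1{|S|}\sum_{i\in S}\Lambda_i(f)^s\Big)^{1/s}\le c_jD_S(f).
\]
\end{lemma}

\begin{proof}
We use induction on $j$. If $S=\{i\}$, then $\|d(f(x+2e_i),f(x))\|_s=2^{1/s}D_S(f)$. Concatenating $m/2$ such steps gives $\Lambda_i(f)\le mD_S(f)$.

For $j\ge1$, split $S$ into blocks $B_1,\dots,B_k$ of size $k^{j-1}$, and consider the Markov chain
\[
Z_0=x,\qquad Z_l=Z_{l-1}+\eps_{B_l}.
\]
Each $Z_l$ is uniform, and $Z_k=x+\eps_S$. By translation invariance,
\[
\E\,d(f(Z_0),f(Z_k-\eps_S'))^s=D_S(f)^s.
\]
Fixing a suitable value of $\eps'$ shows that Proposition \ref{key} applies with any $R>D_S(f)$. For the resulting mappings $g_l$, inequality \eqref{key2} reads
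\begin{equation}\label{blockenergy}
\frac1k\sum_{l=1}^kD_{B_l}(g_l)^s<(bR)^s.
\end{equation}
The pair $(Z_0+me_i,Z_l+me_i)$ has the same law as $(Z_0,Z_l)$. Hence \eqref{key1} and the triangle inequality give
\[
\Lambda_i(f)\le2R+\Lambda_i(g_l).
\]
Use this for $i\in B_l$. By Minkowski's inequality, the induction hypothesis and \eqref{blockenergy},
\[
\Big(\frac1{|S|}\sum_{i\in S}\Lambda_i(f)^s\Big)^{1/s}
\le2R+c_{j-1}\Big(\frac1k\sum_{l=1}^kD_{B_l}(g_l)^s\Big)^{1/s}\le c_jR.
\]
Now let $R$ decrease to $D_S(f)$.
\end{proof}

To prove the theorem, choose $j$ with $k^j\le n<k^{j+1}$. Then
\[
c_j\le\frac2{1-b}+mb^j\le\frac2{1-b}+\frac m{b\,n^{1/q}}.
\]
For every $S$, translation invariance gives
\[
D_S(f)=\|d(f(x+\eps_{S^c}+\eps_S),f(x+\eps_{S^c}+\eps_S'))\|_s
\le2\|d(f(x+\eps),f(x))\|_s.
\]
Raise the inequality of Lemma \ref{blocks} to the power $s$ and average over all $S$ of size $k^j$. This gives \eqref{cot}.\hfill$\Box$

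\section{Metric Markov cotype}\label{s:mar}

Let $\pi$ be a probability measure on a finite set $V$, and let $A$ be a stochastic matrix that is reversible with respect to $\pi$. For $f,g:V\to X$ put
\[
\cE_A(f)=\Big(\sum_{i,j}\pi_iA_{ij}\,d(f(i),f(j))^s\Big)^{1/s},\qquad
d_s(f,g)=\Big(\sum_i\pi_i\,d(f(i),g(i))^s\Big)^{1/s}.
\]
We write $\cA_t=\frac1t\sum_{v=1}^tA^v$ for the Ces\`aro averages of $A$.

\begin{theorem}\label{mcot}
For every integer $t\ge1$ and every $f:V\to X$ there is $g:V\to X$ such that
\[
d_s(f,g)+t^{1/q}\,\cE_A(g)\le C\,\cE_{\cA_t}(f).
\]
\end{theorem}

In the terminology of \cite{MN14}, the space $X$ has metric Markov cotype $q$ with exponent $s$. As in that paper, a calculus for nonlinear spectral gaps follows. Let $\Pi_{ij}=\pi_j$, and let $\gamma(A)$ be the least constant such that $\cE_\Pi(f)^s\le\gamma(A)\cE_A(f)^s$ for all $f:V\to X$.

\begin{corollary}
For all $t\ge1$, we have $\gamma(\cA_t)\le C\big(1+\gamma(A)/t^{s/q}\big)$.
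\end{corollary}

\begin{proof}
With $g$ as in Theorem \ref{mcot}, use $\cE_\Pi(f)\le2d_s(f,g)+\gamma(A)^{1/s}\cE_A(g)$.
\end{proof}

\subsection{Proof of Theorem \ref{mcot}}

Let $P=(I+A)/2$. We first note that
\begin{equation}\label{twopasts}
\cE_{P^{2v}}(f)\le2\,\cE_{P^w}(f)\qquad\text{for integers }0\le v\le w.
\end{equation}
Indeed, start from a state with law $\pi$ and run three independent $P$-chains, for $v$, $v$ and $w-v$ steps. By reversibility, the first two endpoints have joint law $\pi_i(P^{2v})_{ij}$. Each of them, paired with the third, has joint law $\pi_i(P^w)_{ij}$. The triangle inequality gives \eqref{twopasts}.

\begin{lemma}\label{step}
Let $u\ge1$ be an integer. If $\cE_{P^{4hu}}(f)<R$, then there is $g$ with $d_s(f,g)<3R$ and $\cE_{P^{4u}}(g)<bR$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{key} to the stationary chain with transition matrix $P^{2u}$. Its hypothesis holds because $2uk=4hu$. The pair $(Z_l,Z_l')$ has law $\pi_i(P^{4u})_{ij}$, so some $l$ satisfies $\cE_{P^{4u}}(g_l)<bR$. By \eqref{key1} and \eqref{twopasts},
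\[
d_s(f,g_l)\le\cE_{P^{2ul}}(f)+\|d(f(Z_0),g_l(Z_l))\|_s<3R.\qedhere
\]
\end{proof}

Put $E=\cE_{\cA_t}(f)$. Since $\cE_A(f)^s\le tE^s$, we may take $g=f$ if $t<8$ or $E=0$. Otherwise choose $J\ge0$ with $8h^J\le t<8h^{J+1}$.

For $0\le v\le t/2$ we have $\cE_{A^v}(f)\le\cE_{A^{v+w}}(f)+\cE_{A^w}(f)$. Taking $s$-th powers and averaging over $1\le w\le\lfloor t/2\rfloor$ gives
\[
\cE_{A^v}(f)^s\le3\cdot2^sE^s\le(6E)^s.
\]
The matrix $P^{4h^J}$ is a convex combination of these powers $A^v$. Hence $\cE_{P^{4h^J}}(f)<R:=7E$.

Apply Lemma \ref{step} successively with $u=h^{J-1},\dots,h,1$. We obtain $g$ such that
\[
d_s(f,g)\le\frac{3R}{1-b},\qquad\cE_{P^4}(g)<b^JR.
\]
Finally, $P^4\ge A/4$ entrywise, so $\cE_A(g)\le4\cE_{P^4}(g)$. Since $b^J\le h^{-J/q}\le(8h/t)^{1/q}$, the theorem follows.\hfill$\Box$

\subsection{An application to group actions}

Let a group act on $X$ by isometries, which need not preserve $\star$. Let $(W_t)$ be the random walk defined by a symmetric, finitely supported probability measure $\mu$, and put $E_t(x)=\|d(x,W_tx)\|_s$. Lower bounds of the following kind are known for Hilbert spaces \cite{LP} and for spaces whose modulus is of power type \cite{NS}.

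\begin{proposition}
For all $x\in X$ and all integers $t\ge1$,
\[
E_t(x)\ge\frac12\Big(\frac th\Big)^{1/q}\inf_{y\in X}E_2(y).
\]
\end{proposition}

\begin{proof}
Fix $u\ge1$ and put $\rho_l=\inf_y\E\,d(x,W_{lu}y)^s$. Let $\xi,\xi'$ have law $\mu^{*u}$ and be independent of each other and of $z=W_{(l-1)u}^{-1}x$. Every $X$-valued function $W$ of $(\xi,\xi')$ satisfies $\E\,d(z,W)^s\ge\rho_{l-1}$. In particular $\rho_l$ is nondecreasing.

Apply \eqref{3pt} to $z$, $\xi y$ and $\xi'y$, where $y$ nearly attains $\rho_l$. Since $\|d(\xi y,\xi'y)\|_s=E_{2u}(y)$, we get
\[
\inf_yE_{2u}(y)^s\le a^s\rho_l+K(\rho_l-\rho_{l-1}).
\]
Averaging over $1\le l\le k$ gives $\inf_yE_{2u}(y)\le bE_{2hu}(x)$ for every $x$. By iteration, $\inf_yE_2(y)\le b^jE_{2h^j}(x)$.

Choose $j$ with $h^j\le t<h^{j+1}$. The argument for \eqref{twopasts} gives $E_{2h^j}(x)\le2E_t(x)$, and $b^j\le(h/t)^{1/q}$.
\end{proof}

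\section{Extension of H\"older mappings}\label{s:hol}

We now drop the assumption of $p$-convexity. A mapping $f$ on a metric space $(Y,\varrho)$ is {\em $\alpha$-H\"older with constant $H$} if $d(f(u),f(v))\le H\varrho(u,v)^\alpha$ for all $u,v$. Extension theorems with an arbitrary domain go back to Minty \cite{Min} for linear targets. For nonlinear targets of power type, see \cite{MN13,Oht}.

\begin{theorem}\label{holder}
Let $X$ be complete, suppose that $\delta:=\delta(1/30)>0$, and let
\[
0<\alpha\le\frac1{\log_2(26/\delta)}.
\]
Let $A$ be a nonempty subset of a metric space $Y$. Every $\alpha$-H\"older mapping $f:A\to X$ with constant $H$ has an $\alpha$-H\"older extension to $Y$ with constant $16(338/\delta)^2H$.
\end{theorem}

On a bounded space the identity is $\alpha$-H\"older. We thus obtain a metric version of the fact that bounded closed convex subsets of uniformly convex Banach spaces are absolute uniform retracts \cite[Chapter 1]{BL}.

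\begin{corollary}
If $X$ is nonempty, complete, bounded and uniformly convex, then it is a H\"older retract of every metric space containing it.
\end{corollary}

\subsection{Proof of Theorem \ref{holder}}

We may assume that $Y$ is a normed space, since it embeds isometrically into one. By rescaling $X$, we may also assume $H=1$. Put $L=13/\delta$.

Call $F:Y\to X$ an {\em $(r,\omega)$-extension} if $F=f$ on $A$ and $\Omega_F(r)\le\omega$. Subdividing segments of $Y$ shows that such a mapping satisfies
\begin{equation}\label{chain}
d(F(u),F(v))\le\omega\big(1+\varrho(u,v)/r\big).
\end{equation}

\begin{lemma}\label{refine}
Let $r>0$ and $\omega=Lr^\alpha$. For every $(r,\omega)$-extension $F$ there is an $(r/(2L),\omega/2)$-extension $F'$ with $d(F(u),F'(u))\le3\omega$ for all $u\in Y$.
\end{lemma}

\begin{proof}
Put $\sigma=r^\alpha=\omega/L$. Let $\chi$ equal $\omega$ on $A$ and $0$ elsewhere. For $u\in Y$ and $x\in X$, define
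\[
\Phi_u(x)=\sup_{v\in Y}\Big[d(x,F(v))+\chi(v)-\frac{2\omega}r\varrho(u,v)\Big],
\qquad\phi(u)=\inf_{x\in X}\Phi_u(x).
\]
Taking $v=u$ gives $\Phi_u(x)\ge d(x,F(u))+\chi(u)$, and \eqref{chain} gives $\Phi_u(F(u))\le2\omega$. Hence $\chi(u)\le\phi(u)\le2\omega$.

Suppose that $u\in A$ and $x=f(u)$. The terms with $v\notin A$ are at most $\omega$, by \eqref{chain}. The terms with $v\in A$ are at most $\omega+\sigma$, because $t^\alpha\le\sigma(1+t/r)$ for all $t\ge0$. Thus $\Phi_u(f(u))\le\phi(u)+\sigma$. We can therefore choose $F':Y\to X$ such that
\[
F'=f\text{ on }A,\qquad\Phi_u(F'(u))\le\phi(u)+\sigma\text{ for all }u\in Y.
\]
In particular, $d(F'(u),F(u))\le3\omega$.

Let $\varrho(u,u')\le r/(2L)$, and put $x=F'(u)$ and $y=F'(u')$. Since $|\Phi_u-\Phi_{u'}|\le\sigma$, both $\Phi_u(x)$ and $\Phi_u(y)$ are at most
\[
\lambda:=\phi(u)+3\sigma\le3\omega.
\]
Suppose that $d(x,y)>\omega/2$, and put $w=x\star y$. We estimate the terms in $\Phi_u(w)$.

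If $\varrho(u,v)\le6r$, then $x$ and $y$ lie within distance
\[
s_v=\lambda-\chi(v)+2\omega\varrho(u,v)/r\le15\omega
\]
of $F(v)$. We have $d(x,y)\ge s_v/30$ and $s_v\ge d(x,y)/2>\omega/4$. Hence $d(w,F(v))\le(1-\delta)s_v\le s_v-\delta\omega/4$, and the corresponding term is at most $\lambda-\delta\omega/4$.

If $\varrho(u,v)>6r$, we use $d(w,F(u))\le3\omega$, which follows from \eqref{ball}. By \eqref{chain}, the corresponding term is at most $5\omega-\omega\varrho(u,v)/r<-\omega$.

Since $3\sigma=3\delta\omega/13<\delta\omega/4$, we conclude that $\Phi_u(w)<\phi(u)$. This contradiction shows that $d(x,y)\le\omega/2$.
\end{proof}

Assume first that $A$ is bounded, and choose $r_0>0$ at least as large as its diameter. Put
\[
r_j=2^{-j/\alpha}r_0,\qquad\omega_j=Lr_j^\alpha=2^{-j}\omega_0.
\]
The bound on $\alpha$ ensures that $r_{j+1}\le r_j/(2L)$. Extend $f$ to a mapping $F_0$ by giving it one fixed value from $f(A)$ outside $A$. The range of $F_0$ has diameter at most $\omega_0$.

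Lemma \ref{refine} produces $(r_j,\omega_j)$-extensions $F_j$. They converge uniformly to an extension $F$, and $d(F(u),F_j(u))\le6\omega_j$ for all $u$. If $r_{j+1}<\varrho(u,v)\le r_j$, then
\[
d(F(u),F(v))\le13\omega_j\le26L\varrho(u,v)^\alpha.
\]
If $\varrho(u,v)>r_0$, then $d(F(u),F(v))\le13\omega_0\le13L\varrho(u,v)^\alpha$. So a mapping on a bounded set extends with its constant multiplied by at most $C_0=26L$.

For general $A$, fix $o\in A$, write $|u|=\varrho(u,o)$, and put $U_i=\{u\mid2^i\le|u|<2^{i+1}\}$ for $i\in\Z$. For each even $i$, let $G_i$ be an extension, with constant $C_0$, of the restriction of $f$ to $\{u\in A\mid|u|\le2^{i+2}\}$. Define $f'$ to be $f$ on $A$ and $G_i$ on $U_i$ for even $i$. On its domain, $d(f'(u),f(o))\le C_0|u|^\alpha$.

Consider two points of this domain with $|u|\le|v|$. If $|v|\ge2|u|$, then
\[
d(f'(u),f'(v))\le2C_0|v|^\alpha\le4C_0\varrho(u,v)^\alpha.
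\]
If $|v|<2|u|$, then either both points belong to $A$, or $f'$ agrees with a single $G_i$ at both. Thus $f'$ has constant $4C_0$. Repeating the construction for $f'$ and the odd annuli gives an extension to $Y$ with constant $16C_0^2$.\hfill$\Box$

\section{Spaces whose modulus depends on the scale}\label{s:scale}

In this section $X$ is only assumed to be uniformly convex on bounded sets. It need not be complete, geodesic or $p$-convex. The integer $k$ is now arbitrary.

\begin{theorem}\label{grids}
For all $k\ge1$, $L\ge0$ and $\sigma>0$ there is $n$ with the following property. If $\varphi:\{0,\dots,k\}^n\to X$ satisfies $d(\varphi(u),\varphi(v))\le L$ whenever $\|u-v\|_\infty\le1$, then there are $u,v$ with
\[
\|u-v\|_\infty=k,\qquad d(\varphi(u),\varphi(v))\le2L+\sigma.
\]
\end{theorem}

Let $\mathcal Y$ be the disjoint union of the grids $\{0,\dots,n\}^n$, $n\ge1$, each with the metric of $\ell_\infty^n$. Put points of the $n$-th and $n'$-th grids at distance $\max\{n,n'\}$ when $n\ne n'$. This is a locally finite metric space.

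\begin{corollary}
The space $\mathcal Y$ does not embed coarsely into $X$. The space $c_0$ embeds into $X$ neither coarsely nor uniformly. In particular, these conclusions hold for all uniformly convex metric spaces and all $UCW$-hyperbolic spaces.
\end{corollary}

\begin{proof}
Every grid $\{0,\dots,k\}^n$ embeds isometrically into $\mathcal Y$ and into $c_0$. Hence any $\varphi:\mathcal Y\to X$ satisfies $\omega_\varphi(k)\le2\Omega_\varphi(1)$ for all $k$. By rescaling the grids, any $\varphi:c_0\to X$ satisfies $\omega_\varphi(k\lambda)\le2\Omega_\varphi(\lambda)$ for all $k$ and $\lambda>0$. Take $\lambda=1$, respectively $\lambda=1/k$, and let $k\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{grids}}

We need a substitute for weak cluster points. Call $c$ a {\em shadow} of a sequence $(x_n)$ if for all $N$ and $\sigma>0$ there is $N'>N+1$ such that
\begin{equation}\label{shadow}
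d(z,c)\le\max_{N<n<N'}d(z,x_n)+\sigma\qquad\text{for all }z\in X.
\end{equation}
The next proof is the usual argument for intersecting decreasing convex sets, as in \cite{GKM,GR,KL}.

\begin{lemma}\label{shadows}
If $X$ is complete, every bounded sequence in $X$ has a shadow.
\end{lemma}

\begin{proof}
Let $H_N$ be the smallest set that contains $\{x_n\mid n>N\}$ and is closed under $\star$. Fix $o\in X$. The numbers $\rho_N=\inf_{w\in H_N}d(o,w)$ are nondecreasing and converge to a finite limit $\rho$. Choose $w_N\in H_N$ with $d(o,w_N)\le\rho_N+1/N$.

If $M\ge N$, then $w_N\star w_M\in H_N$. Thus $d(w_N,w_M)\ge\eps$ implies
\[
\rho_N\le\rho+1/N-\theta(\rho+1,\eps),
\]
which is impossible for large $N$. Therefore $(w_N)$ converges, and its limit $c$ lies in the closure of every $H_N$. Each point of $H_N$ is obtained by applying $\star$ to finitely many $x_n$ with $n>N$. Now \eqref{shadow} follows from \eqref{ball}.
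\end{proof}

Suppose that the theorem fails for some $k,L,\sigma$, and choose a counterexample $\varphi_n$ for every $n$. Its range has diameter at most $kL$. Let $X^*$ be the ultralimit of the pointed spaces $(X,\varphi_n(0))$ along a nonprincipal ultrafilter. It is complete. Fix a representing sequence for each of its points, and apply $\star$ coordinatewise to these representatives. This defines a center map on $X^*$, which is uniformly convex on bounded sets with the function $\theta(r+1,\eps/2)$.

For integers $1\le a_1<\dots<a_k$, put
\[
\iota_n(a)=\big(\#\{i\mid a_i\ge j\}\big)_{j=1}^n\in\{0,\dots,k\}^n.
\]
Let $f(a)\in X^*$ be represented by the sequence $(\varphi_n(\iota_n(a)))_n$. The mapping $f$ is bounded. If $a$ and $b$ interlace, then $\|\iota_n(a)-\iota_n(b)\|_\infty\le1$. If $a_k<a_1'\le n$, then $\|\iota_n(a)-\iota_n(a')\|_\infty=k$. Consequently,
\begin{align}
d(f(a),f(b))&\le L&&\text{if }a_1<b_1<a_2<\dots<a_k<b_k,\label{near}\\
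d(f(a),f(a'))&\ge2L+\sigma&&\text{if }a_k<a_1'.\label{far}
\end{align}

Extend $f$ to shorter increasing tuples by downward induction on their length. Let $f(b_1,\dots,b_{j-1})$ be a shadow of the sequence $n\mapsto f(b_1,\dots,b_{j-1},n)$, defined for large $n$. By \eqref{shadow}, all the new values stay in any closed ball containing the old ones, so Lemma \ref{shadows} applies at every stage. Let $c$ be the value at the empty tuple.

Put $\sigma'=\sigma/(4k)$ and choose $a_1$ arbitrarily. Once $a_1,\dots,a_j$ have been chosen, where $j\le k$, only finitely many tuples satisfy
\[
a_1<b_1<a_2<\dots<b_{j-1}<a_j.
\]
By \eqref{shadow}, we can choose $a_{j+1}>a_j+1$ so that, for all these tuples and all $z\in X^*$,
\[
d(z,f(b_1,\dots,b_{j-1}))\le\max_{a_j<b_j<a_{j+1}}d(z,f(b_1,\dots,b_j))+\sigma'.
\]
Combine these $k$ inequalities with $z=f(a)$, where $a=(a_1,\dots,a_k)$. By \eqref{near},
\[
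d(f(a),c)\le L+\sigma/4.
\]
Repeat the construction with $a_1'>a_k$. The resulting tuple $a'$ satisfies $d(f(a),f(a'))\le2L+\sigma/2$, contrary to \eqref{far}.\hfill$\Box$

\section{Effective exponents}\label{s:eff}

For spaces with convex distance functions, the exponent $q$ is controlled by one value of the modulus.

\begin{theorem}\label{effective}
Let $X$ be $1$-convex with $\delta:=\delta(1/4)>0$. Then the results of Sections \ref{s:cot} and \ref{s:mar} hold with $s=2$ and an exponent
\[
q\le17+4\log_2(1/\delta).
\]
The factor on the right of \eqref{cot} is at most $14+3mn^{-1/q}$.
\end{theorem}

\begin{proof}
In the proof of Lemma \ref{three}, take $\eps=1/4$ and $a=1/2$, so that $\tau=1-\delta/2$. Since $1-\delta\le\tau^2$, formula \eqref{kappa} gives
\[
\kappa_1\ge1-\tau^2\ge\frac{3\delta}4,\qquad
\kappa_2=\min_{0\le t\le\tau}\frac{(1-t)^2}{2(1+t^2)}\ge\frac{\delta^2}{16}.
\]
We may therefore take $K=64/\delta^2$. Then \eqref{param} holds with $k=2\lceil128/\delta^2\rceil$ and $b=1/\sqrt2$. It follows that
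\[
q=2\log_2k\le2\log_2(258/\delta^2)\le17+4\log_2(1/\delta).
\]
Finally, $4/(1-b)<14$ and $2/b<3$.
\end{proof}

The logarithmic dependence on $\delta$ cannot be improved. For $X=\ell_r$ with $2\le r<\infty$, Clarkson's inequality \cite{Cla} gives
\[
\delta(1/4)\ge1-(1-8^{-r})^{1/r}\ge8^{-r}/r\ge16^{-r}.
\]
Since $\ell_r$ embeds into itself, the proof of Corollary \ref{lr} shows that an inequality of the form \eqref{cot} can hold only if $q\ge r\ge\frac14\log_2(1/\delta(1/4))$.

\end{document}
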